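\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}

\title{On the Classification of Quantum Homogeneous Spaces\\ of a $q$-Deformed Compact Lie Group}
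\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the coideal $*$-subalgebras of the quantized function algebra of a compact connected Lie group $G$, for every $0<q<1$. All of them are induced from quantum symmetric spaces of Levi subgroups. This also classifies the indecomposable module $C^*$-categories over $\Rep G_q$ endowed with a point.
\end{abstract}

\section{Introduction}

We work over $\CC$ and fix a real number $q$ with $0<q<1$. The module categories over a tensor category play the role of its homogeneous spaces, and listing them is a basic problem of the theory. Over a group-theoretical fusion category the answer is complete: they come from subgroups equipped with $2$-cochains \cite{Os}, and Natale \cite{Na} determined which of these are equivalent. Here we pass from finite groups to the $q$-deformations of compact Lie groups, where indecomposable module $C^*$-categories correspond to ergodic actions \cite{DY}.

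Let $G$ be the product of a simply connected compact Lie group and a torus, and let $\Oo=\Oo(G_q)$ be its quantized function algebra. A \emph{coideal $*$-subalgebra} is a unital $*$-subalgebra $B\subseteq\Oo$ with $\Delta(B)\subseteq\Oo\otimes B$. These algebras are the quantum homogeneous spaces with a base point. For $q=1$ they correspond to the closed subgroups of $G$. By taking closures, they are in bijection with the coideal $C^*$-subalgebras of $C(G_q)$ and with the coideal von Neumann subalgebras of $L^\infty(G_q)$.

Two families of examples are well known: the quotients by closed quantum subgroups, and the quantum symmetric spaces \cite{Po1,No,Le1}. They can be combined by inducing a symmetric space from a Levi subgroup. Our aim is to prove that no other examples exist.

Let $T\subseteq G$ be a maximal torus, $P$ its character lattice, and $\alpha_i$, $i\in I$, the simple roots. Fix a Weyl invariant inner product for which the short roots of each simple factor have squared length $2$, and put $q_i=q^{(\alpha_i,\alpha_i)/2}$. For $X\subseteq I$, let $w_X$ be the longest element of the corresponding Weyl group. A \emph{datum} $\dd=(J,X,\tau,\Lambda,c,s)$ consists of the following.
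\begin{itemize}
\item Subsets $X\subseteq J\subseteq I$, and a permutation $\tau$ of $J$ which preserves the inner products of the simple roots, with $\tau^2=\id$ and $\alpha_{\tau k}=-w_X\alpha_k$ for $k\in X$. We put $\theta\alpha_i=-w_X\alpha_{\tau i}$ for $i\in J$.
\item A subgroup $\Lambda\subseteq P$ which contains $\alpha_i-\theta\alpha_i$ and is orthogonal to $\alpha_i+\theta\alpha_i$, for all $i\in J$.
\item Complex numbers $c_i\neq0$ and $s_i$, for $i\in J\setminus X$, with $s_i=0$ unless $\alpha_i\in\Lambda$.
\end{itemize}
Let $l_i$ be the height of $w_X\alpha_i-\alpha_i$. We call $\dd$ \emph{admissible} if, for all $i\in J\setminus X$,
\begin{gather}
c_i\overline{c_{\tau i}}=(-1)^{l_i}q^{(\alpha_i,\theta\alpha_i-\alpha_i)},\qquad \overline{s_i}=q_i^2\,\overline{c_i}\,s_i,\label{A1}\\
c_i=c_{\tau i}\quad\text{if }(\alpha_i,\theta\alpha_i)=0,\label{A2}\\
\langle\Lambda,\alpha_i^\vee\rangle\subseteq2\ZZ\quad\text{if }\theta\alpha_i=-\alpha_i.\label{A3}
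\end{gather}
Condition \eqref{A1} forces $l_i$ to be even when $\tau i=i$. Thus $(X,\tau)$ is a Satake diagram on $J$, the case $X=J$ being allowed.

Our main result is the following classification.

\begin{Theorem}\label{main}
The assignment $\dd\mapsto B(\dd)$ is a bijection from the set of admissible data onto the set of coideal $*$-subalgebras of $\Oo(G_q)$.
\end{Theorem}

In this statement $B(\dd)$ is the span of the matrix coefficients $\langle v,\,\cdot\,\xi\rangle$ such that $x\xi=\eps(x)\xi$ for all $x\in U(\dd)$. The algebra $U(\dd)$ is generated by the $E_k$, $F_k$ with $k\in X$, the annihilator $\Lambda^\perp$ of $\Lambda$ in the complex torus $T_\CC$, and the elements
\begin{equation}\label{Y}
Y_i=F_i+c_i\widehat E_{\tau i}K_i^{-1}+s_i(K_i^{-1}-1),\qquad i\in J\setminus X,
\end{equation}
where $\widehat E_j$ is the root vector of weight $w_X\alpha_j$ defined in Section~\ref{sec-M}. So $U(\dd)$ is one of Letzter's coideal subalgebras for the Levi subalgebra of type $J$, enlarged by a subgroup of the torus. Every compact connected Lie group is a quotient of such a $G$ by a finite central subgroup. For this quotient one keeps the data for which $\Lambda$ lies in its character lattice.

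For $G=SU(2)$ the classification is due to Tomatsu \cite{To2}, following Podle\'s \cite{Po1,Po2}. To our knowledge it was open for every simple group of higher rank, where the known results need additional hypotheses. Tomatsu \cite{To1} characterized the coideals that come from quantum subgroups. Heckenberger, Schneider and Kolb \cite{HS,HK} treated coideal subalgebras of $U_q(\mathfrak g)$ that contain the torus. Letzter \cite{Le1} characterized her algebras among those that specialize at $q=1$ to the enveloping algebra of a symmetric subalgebra. The semiclassical counterpart of Theorem~\ref{main} is contained in Karolinsky's classification of Poisson homogeneous spaces \cite{Ka}, which suggests the answer. In our setting $q$ is a fixed number, and $B$ is not assumed to be a deformation of anything. The list for $SU(3)$ is given in Example~\ref{ex}.

The characters of $\Oo$ form the group $T$, and so $T$ acts on coideals by conjugation. An element $t\in T$ takes $B(\dd)$ to $B(t\cdot\dd)$, where $t\cdot\dd$ is obtained by
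\begin{equation}\label{conj}
c_i\mapsto(\alpha_i-\theta\alpha_i)(t)\,c_i,\qquad s_i\mapsto\alpha_i(t)\,s_i.
\end{equation}
Theorem~\ref{main} therefore also determines the conjugacy classes.

There is an equivalent statement for module categories. A \emph{point} of an indecomposable semisimple right module $C^*$-category $\M$ over $\Rep G_q$ is a pair $(N,F)$, where $F$ is a unitary module functor from $\M$ to finite-dimensional Hilbert spaces and $N$ is an object with $\dim F(N)=1$. Let $\M(\dd)$ be the category of unitary $U(\dd)$-modules that embed in a representation of $G_q$. The trivial module and the forgetful functor form a point of $\M(\dd)$.

\begin{Theorem}\label{main2}
Every indecomposable module $C^*$-category over $\Rep G_q$ with a point is equivalent, together with its point, to $\M(\dd)$ for a unique admissible datum $\dd$.
\end{Theorem}

We do not treat module categories without points, nor equivalences that ignore the point. As an application we obtain the following, proved for $U_q(2)$, $SU_q(2)$ and $SO_q(3)$ in \cite{FST}.

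\begin{Corollary}\label{idem}
Every idempotent state on $C(G_q)$ is the Haar state of a closed quantum subgroup.
\end{Corollary}

The proofs are completed in Section~\ref{demo}. The braiding makes $B$ act by triangular operators on every representation, as in $\alpha$-induction \cite{BE}. Comparing this action with that of the stabilizer of $B$, we show that $B$ is induced from a multiplicity free coideal of a Levi subgroup (Proposition~\ref{levi}). A localization of the latter consists of functions on the Borel subgroup (Lemma~\ref{local}). Extending the skew derivations $F_i$ to this localization produces the elements \eqref{Y} (Lemma~\ref{gens}).

Standard facts on quantized enveloping algebras and compact quantum groups can be found in \cite{Ja,NT,VY}.

\section{Preliminaries and notation}

\subsection{}\label{sec-U}
Here and in Sections~\ref{sec-stab} and~\ref{sec-M}, $G$ may be any compact connected Lie group. Let $T_\CC=\Hom(P,\CC^\times)$. For $\beta\in P\otimes\mathbb R$ define $K_\beta\in T_\CC$ by $\mu(K_\beta)=q^{(\beta,\mu)}$, and put $K_i=K_{\alpha_i}$. The algebra $U$ is generated by the group $T_\CC$ and elements $E_i$, $F_i$ of weights $\alpha_i$, $-\alpha_i$, subject to the quantum Serre relations and $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})/(q_i-q_i^{-1})$. It is a Hopf $*$-algebra in which $T_\CC$ is group-like, $t^*=\bar t$, and
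\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i.
\]
The subalgebra generated by the $E_i$ is denoted $U^+$.

By a \emph{module} we mean a finite-dimensional $*$-representation of $U$ with weights in $P$. We write $V(\lambda)$ for the irreducible module of \emph{lowest} weight $\lambda$, and $v_\lambda$ for a unit lowest weight vector. The \emph{lowest coefficient} of $\xi\in V(\lambda)$ is $\langle v_\lambda,\xi\rangle$. One has
\begin{equation}\label{pres}
V(\lambda)\cong U^+\Big/\sum_iU^+E_i^{n_i+1},\qquad n_i=-\langle\lambda,\alpha_i^\vee\rangle.
\end{equation}

The Hopf $*$-algebra $\Oo$ is spanned by the functionals $u_{v,w}(x)=\langle v,xw\rangle$ on $U$. They satisfy $u_{v,w}u_{v',w'}=u_{v\otimes v',w\otimes w'}$ and $S(u_{v,w})^*=u_{w,v}$. The dual $\U=\Oo^*=\prod_\lambda\End V(\lambda)$ is a $*$-algebra that acts on every module, and we regard elements of $U$ as elements of $\U$.

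We use the braiding $\sigma\colon V'\otimes V\to V\otimes V'$ of \cite[Theorem~7.3]{Ja}. If $v\in V$ has weight $\mu$, then
\begin{equation}\label{braid}
\sigma(v'\otimes v)=v\otimes K_{-\mu}v'-\sum_i(q_i-q_i^{-1})F_iv\otimes E_iK_{-\mu}v'+\cdots,
\end{equation}
where in the omitted terms at least two of the $F_i$ are applied to $v$. For $a\in\Oo$ define $\ell(a)\in\End V$ by $\ell(u_{w',v'})v=(\id\otimes\langle w',\cdot\,\rangle)\sigma(v'\otimes v)$.

For $J\subseteq I$, let $L_J\supseteq T$ be the Levi subgroup with simple roots $\alpha_i$, $i\in J$. Every module for $L_J$ is a summand of a module for $G$. Thus restriction maps $\Oo$ onto the quantized function algebra $\Oo_J$ of $L_J$, and $\U_J=\Oo_J^*$ is a subalgebra of $\U$.

\subsection{}\label{sec-stab}
Let $B$ be a coideal $*$-subalgebra. For a module $V$, let $V^B$ be the space of those $\xi\in V$ with $u_{v,\xi}\in B$ for all $v$. These coefficients span $B$. The \emph{stabilizer} of $B$ is
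\[
\I=\{x\in\U\colon x(\xi\otimes w)=\xi\otimes xw\text{ for all modules }V,V'\text{ and all }\xi\in V^B,\ w\in V'\}.
\]
Equivalently, $\I$ is the annihilator of $B^+\Oo$, where $B^+=B\cap\ker\eps$. An element $y\in U$ lies in $\I$ if $\Delta(y)=\sum y'\otimes y''$ with each $y'$ acting on all the spaces $V^B$ by $\eps(y')$. For a subalgebra $C\subseteq\U$, put $V^C=\{\xi\in V\colon x\xi=\eps(x)\xi\text{ for all }x\in C\}$.

The next lemma is a standard part of the Galois correspondence for coideals \cite{ILP,To1}. We prove it in order to fix conventions.

\begin{Lemma}\label{stab}
{\rm(i)} $\I$ is a $*$-subalgebra of $\U$. If $W\subseteq V$ is $\I$-stable, then so is $W\otimes V'$.

{\rm(ii)} Let $p$ be the orthogonal projection of $V$ onto $V^B$. The map $\Pi\colon\Oo\to B$, $\Pi(u_{v,w})=u_{v,pw}$, is left $B$-linear, and $V^B=V^\I$.

{\rm(iii)} If $C\subseteq U$ is a unital $*$-subalgebra with $\Delta(C)\subseteq C\otimes U$, then the $u_{v,\xi}$ with $\xi\in V^C$ span a coideal $*$-subalgebra.
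\end{Lemma}

\begin{proof}
(i) Clearly $\I$ is a subalgebra. It is stable under $x\mapsto x(\,\cdot\,a)$ for $a\in\Oo$, which gives the second claim. For $b\in B^+$, the identity $\sum b_{(2)}S^{-1}(b_{(1)})=0$ shows that $S^{-1}(b)\in B^+\Oo$. The multiplicative map $a\mapsto S(a)^*=S^{-1}(a^*)$ therefore preserves $B^+\Oo$, and so $\I^*=\I$.

(ii) By the orthogonality relations, $\Pi$ is the orthogonal projection onto $B$ for the inner product $h(a^*a')$, where $h$ is the Haar state. It is left $B$-linear because $B=B^*$. Hence $p=\eps\circ\Pi$ vanishes on $B^+\Oo$. So $p\in\I$ and $\eps(p)=1$, whence $V^\I\subseteq V^B$. The other inclusion is clear.

(iii) For $x\in C$ and $\xi\in V^C$ we have $x(\xi\otimes w)=\xi\otimes xw$, so the span is a subalgebra. Applying $\sum S^{-1}(x_{(2)})x_{(1)}=\eps(x)$ to $\xi$ gives $S^{-1}(x)\xi=\eps(x)\xi$. Since $a^*(y)=\overline{a(S^{-1}(y^*))}$, the span is closed under $*$.
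\end{proof}

\subsection{}
Let $G$ be as in the Introduction. Let $\pi_i$ be the standard infinite-dimensional irreducible $*$-representation of $\Oo(SU_{q_i}(2))$, pulled back to $\Oo$. It satisfies $\ker\pi_i\subseteq\ker\eps$. By Soibelman's theorem \cite[Chapter~3]{KS}, every irreducible $*$-representation of $\Oo$ has the form $\pi_{i_1}\otimes\dots\otimes\pi_{i_r}\otimes t$ with $t\in T$. We need the following known consequence.

\begin{Lemma}\label{subgroups}
Let $\mathfrak a\subseteq\Oo$ be a Hopf $*$-ideal. There is $J\subseteq I$ such that $\mathfrak a$ contains the kernel of $\Oo\to\Oo_J$, and $E_i$, $F_i$ vanish on $\mathfrak a$ for all $i\in J$.
\end{Lemma}

\begin{proof}
The quotient $\Oo/\mathfrak a$ is the Hopf $*$-algebra of a compact quantum group. So $\mathfrak a$ is the intersection of the kernels of the irreducible $*$-representations that vanish on it. Let $J$ be the set of indices occurring in these representations. They all factor through $\Oo_J$, which proves the first claim.

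Let $i\in J$. Replacing factors $\pi_j$ by $\eps$, we see that $\pi_i\otimes t$ and $t$ vanish on $\mathfrak a$ for some $t\in T$. Then so do $t^{-1}$ and $\pi_i$. Every proper closed quantum subgroup of $SU_{q_i}(2)$ lies in the circle \cite{Po2}. Hence the image of $\mathfrak a$ in $\Oo(SU_{q_i}(2))$ is zero.
\end{proof}

\subsection{}\label{sec-M}
Let $X\subseteq I$, and let $U_X$ be the Hopf $*$-subalgebra generated by $E_k,F_k,K_k^{\pm1}$, $k\in X$. Put $\ad(x)y=\sum x_{(1)}yS(x_{(2)})$. For $j\notin X$, the space $M_j=\ad(U_X)E_j\subseteq U^+$ is a finite-dimensional irreducible $U_X$-module with lowest weight vector $E_j$; see \cite[Sections~3 and~4]{Ko}. Expanding $\Delta(\ad(x)E_j)$ gives
\begin{equation}\label{coprodM}
\Delta(m)\in m\otimes1+U_XK_j\otimes M_j,\qquad m\in M_j.
\end{equation}

Take a reduced expression of $w_X$, with indices $k_1,\dots,k_r$. In an irreducible $U_X$-module, the monomial in divided powers $E_{k_1}^{(a_1)}\cdots E_{k_r}^{(a_r)}$, with each exponent in turn as large as possible, maps the lowest weight line onto the highest one. This \emph{raising map} does not depend on the reduced expression \cite[Section~39.3]{Lu}. The analogous \emph{lowering map}, built from the $F_k$, is its inverse, as one sees by reversing the expression. We let $\widehat E_j\in M_j$ be the image of $E_j$ under the raising map.

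The \emph{level} of $\sum m_i\alpha_i$ is $\sum_{i\notin X}m_i$. Put $M=\bigoplus_{j\notin X}M_j$. Let $\lambda$ be an antidominant weight with $(\lambda,\alpha_i)=0$ exactly for $i\in X$. Then
\begin{equation}\label{inj}
M\to V(\lambda),\qquad m\mapsto mv_\lambda,\qquad\text{is injective},
\end{equation}
since this map is $U_X$-linear and nonzero on each $E_j$. For $k\in X$ and a weight vector $m$ we have $E_km\in\ad(E_k)m+\CC mE_k$. Together with \eqref{inj}, this shows that $M$ maps isomorphically onto the part of level one of $U^+/\sum_{k\in X}U^+E_k$.

\section{Coideal $*$-subalgebras of $\Oo(G_q)$}

\subsection{}\label{sec-exist}
We begin with the algebras $U(\dd)$. In this subsection $\dd$ is a datum, and $V(\lambda)$ denotes a module for $L_J$. The map $\theta$ extends linearly to an isometric involution which fixes $\alpha_k$ for $k\in X$. So $\Lambda$ is orthogonal to these $\alpha_k$ and to all $\alpha_i-\alpha_{\tau i}$. In particular $U_X\subseteq U(\dd)$. If $\alpha_i\in\Lambda$, then $\theta\alpha_i=-\alpha_i$. The latter equality implies $\tau i=i$ and $\widehat E_i=E_i$.

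Parts (i) and (ii) below are familiar from Letzter's work. For formulas of the kind in part (iii), compare \cite{DNTY,DM}.

\begin{Lemma}\label{basic}
{\rm(i)} $\Delta(Y_i)\in Y_i\otimes K_i^{-1}+U_X\Lambda^\perp\otimes U$. Hence $\Delta(U(\dd))\subseteq U(\dd)\otimes U$.

{\rm(ii)} A nonzero vector of $V(\lambda)$ killed by all $Y_i$ and all $F_k$, $k\in X$, has nonzero lowest coefficient.

{\rm(iii)} $U(\dd)^*$ contains the elements \eqref{Y} formed with the parameters
\[
c_i'=(-1)^{l_i}q^{(\alpha_i,\theta\alpha_i-\alpha_i)}/\overline{c_{\tau i}},\qquad s_i'=q_i^{-2}\,\overline{s_i}/\overline{c_i}.
\]
In particular, $U(\dd)^*=U(\dd)$ if \eqref{A1} holds.
\end{Lemma}

\begin{proof}
Part (i) follows from \eqref{coprodM}, because $K_{\tau i}K_i^{-1}\in\Lambda^\perp$. In (ii), the component of least height is killed by every $F_i$, $i\in J$, so it is a multiple of $v_\lambda$.

(iii) Let $j=\tau i$, and let $\gamma=(\alpha_i-\theta\alpha_i)/2$. This is the orthogonal projection of both $\alpha_i$ and $\alpha_j$ onto $\mathbb R\Lambda$. Thus $K_{-\gamma}$ commutes with $U_X$, and $K_iK_{-\gamma}$, $K_jK_{-\gamma}$ lie in $\Lambda^\perp$. Hence $U(\dd)$ contains $(F_jK_j+c_j\widehat E_i+s_j)K_{-\gamma}$. Its adjoint is
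\begin{equation}\label{adjoint}
\big(q^{-(\gamma,\gamma)}E_j+q^{(\gamma,\gamma)}\,\overline{c_j}\,\widehat E_i^{\,*}+\overline{s_j}\big)K_{-\gamma}.
\end{equation}
We have $(\ad(x)y)^*=\ad(S(x)^*)y^*$ and $S(E_k)^*=-F_k$. So $\widehat E_i^{\,*}$ is $(-1)^{l_i}$ times the image of $F_iK_i$ under the lowering map of $M_i^*=\ad(U_X)(F_iK_i)$. This $U_X$-module is isomorphic to $M_j$, since the highest weights $-\alpha_i$ and $-\theta\alpha_i$ agree on the coroots of $X$.

Apply to \eqref{adjoint} the adjoint action of the raising monomial of $M_j$. This monomial is $1$ when $s_j\ne0$, and in that case $j=i$. We find that $U(\dd)^*$ contains
\[
\big(q^{-(\gamma,\gamma)}\widehat E_j+(-1)^{l_i}q^{(\gamma,\gamma)}\,\overline{c_j}\,F_iK_i+\overline{s_j}\big)K_{-\gamma}.
\]
Multiply on the right by $(K_iK_{-\gamma})^{-1}$ and normalize the coefficient of $F_i$. Since $-2(\gamma,\gamma)=(\alpha_i,\theta\alpha_i-\alpha_i)$, the claim follows.
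\end{proof}

The following computation goes back to Koornwinder \cite{Kw}. We write $[x]=(z^x-z^{-x})/(z-z^{-1})$.

\begin{Lemma}\label{sl2}
Let $Y=F+cEK^{-1}+s(K^{-1}-1)\in U_z(\mathfrak{sl}_2)$, where $z$ is $q_i$ or an indeterminate. Let $V_n$ be the irreducible module of dimension $n+1$.

{\rm(i)} If $n$ is even, then $Y$ kills a vector of $V_n$ with lowest coefficient $1$.

{\rm(ii)} If $n$ is odd, $z=q_i$, $|c|=z^{-2}$ and $\bar s=z^2\bar cs$, then $Y$ is injective on $V_n$.
\end{Lemma}

\begin{proof}
(i) If $w$ is a lowest weight vector of $V_2$, then $Y$ kills $w-[2]^{-1}\big(s(z^2-1)Ew+cz^2E^2w\big)$. Since $\Delta(Y)=Y\otimes K^{-1}+1\otimes Y$, it also kills the tensor powers of this vector. Project these onto $V_n$.

(ii) After conjugating by the circle and rescaling $Y$, we may assume that $c=z^{-2}$ and that $s$ is real. Then $Y(s)=F+cEK^{-1}+sK^{-1}$ is self-adjoint. Write $s=z^{-1/2}[x]$ with $x$ real. On $V_1$, the operator $Y(s)$ has trace $s(z+z^{-1})$ and determinant $s^2-z^{-1}$. So its eigenvalues are $z^{-1/2}[x\pm1]$. If $Y(s)\eta=s'\eta$, then $Y(s)$ acts on $\eta\otimes V_1$ as $Y(s')$ acts on $V_1$. By induction, the eigenvalues on $V_1^{\otimes n}$ are among the $z^{-1/2}[x+k]$ with $k\equiv n\pmod 2$. For odd $n$ they all differ from $s$.
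\end{proof}

Next comes the quantum Cartan--Helgason theorem of Letzter \cite{Le2}. We need it at a numerical value of $q$ and for all admissible parameters, so we deduce it from the quantum Iwasawa decomposition. This is the only place where that decomposition is used.

\begin{Proposition}\label{CH}
Let $\dd$ be admissible and let $\lambda$ be antidominant for $L_J$. Then $V(\lambda)^{U(\dd)}$ has dimension $1$ if $\lambda\in\Lambda$, and is zero otherwise.
\end{Proposition}

\begin{proof}
By Lemma~\ref{basic}(ii), the dimension is at most $1$, and a nonzero fixed vector forces $\lambda\in\Lambda$. Assume that $\lambda\in\Lambda$.

Replace $q$ by an indeterminate $z$, keeping the numbers $c_i$ and $s_i$. Let $\mathbf U$ be the algebra over $\CC(z)$ generated by $E_i,F_i,K_i^{\pm1}$, $i\in J$. Consider the following subalgebras:
\begin{itemize}
\item $\mathbf B$, generated by $U_X$, the $Y_i$, and the $K_\beta\in\mathbf U$ with $\theta\beta=\beta$;
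\item $\mathbf N$, generated by the $M_j$, $j\in J\setminus X$;
\item $\mathbf A$, generated by $K_i^{\pm1}$, for one $i$ in each $\tau$-orbit of $J\setminus X$.
\end{itemize}
The Iwasawa decomposition \cite[Section~6]{Ko}, \cite[Section~2]{Le2} says that multiplication $\mathbf N\otimes\mathbf A\otimes\mathbf B\to\mathbf U$ is bijective. Its hypotheses are that $(X,\tau)$ is a Satake diagram, that \eqref{A2} holds, and that $s_i=0$ unless $\theta\alpha_i=-\alpha_i$ and $\langle\alpha_i,\alpha_j^\vee\rangle$ is even for all $j$ with $\theta\alpha_j=-\alpha_j$. The last one follows from \eqref{A3}.

Define $\phi(nkx)=\eps(n)\lambda(k)\eps(x)$ for $n\in\mathbf N$, $k\in\mathbf A$, $x\in\mathbf B$. Then $\phi(yx)=\phi(y)\eps(x)$ for $y\in\mathbf U$, $x\in\mathbf B$. The algebra $\mathbf N$ is stable under the adjoint action of $U_X$ and of the torus, and $\lambda$ is orthogonal to the $\theta$-fixed weights. It follows that $\phi(E_iy)=0$ and $\phi(K_iy)=\lambda(K_i)\phi(y)$ for all $i\in J$. So $\phi$ is a functional on the right Verma module $m\mathbf U$ defined by $mE_i=0$, $mK_i=\lambda(K_i)m$.

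The right module $V(\lambda)^*$ is the quotient of $m\mathbf U$ by the submodules generated by the singular vectors $m_i=mF_i^{n_i+1}$, with $n_i$ as in \eqref{pres}. As $m_i\mathbf U=m_i\mathbf B$, the functional $\phi$ descends to $V(\lambda)^*$ provided that all $\phi(m_i)$ vanish.

If $\theta\alpha_i\ne-\alpha_i$, then $K_{\alpha_i+\theta\alpha_i}\in\mathbf B$ acts on $m_i$ by a scalar other than $1$, so $\phi(m_i)=0$. If $\theta\alpha_i=-\alpha_i$, then $n_i$ is even by \eqref{A3}. The equations $\phi(mF_i^rY_i)=0$ and $\phi(m)=1$ determine all the values $\phi(mF_i^r)$. Lemma~\ref{sl2}(i) provides a solution that vanishes on $m_i$. So again $\phi(m_i)=0$.

We have found a nonzero $\mathbf B$-fixed vector over $\CC(z)$. Rescale it to a primitive vector in the standard form of $V(\lambda)$ over the local ring at $z=q$, and specialize. This gives a nonzero $\xi\in V(\lambda)$ fixed by $U_X$ and killed by the $Y_i$. For $t\in\Lambda^\perp$ we have $tY_it^{-1}=\alpha_i(t)^{-1}Y_i$, so $t\xi$ has the same properties. By Lemma~\ref{basic}(ii), $t\xi=\lambda(t)\xi=\xi$.
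\end{proof}

\subsection{}
From now on $B$ is an arbitrary coideal $*$-subalgebra of $\Oo$, with stabilizer $\I$.

\begin{Lemma}\label{FK}
If $F_i+aK_i^{-1}\in\I$ for some $a\in\CC$, then $K_i^{\pm1},E_i,F_i\in\I$.
\end{Lemma}

\begin{proof}
Let $y=F_i+aK_i^{-1}$. Then $y^*=K_i^{-1}E_i+\bar aK_i^{-1}$, and
\[
y^*y-q_i^2yy^*=\frac1{q_i-q_i^{-1}}+\Big(\frac{q_i}{1-q_i^2}+(1-q_i^2)|a|^2\Big)K_i^{-2}.
\]
The coefficient of $K_i^{-2}$ is positive, so $K_i^{-2}\in\I$. The positive operator $K_i$ then fixes every $V^B$, and $K_i^{\pm1}\in\I$. Hence $F_i\in\I$ and $E_i=K_iF_i^*\in\I$.
\end{proof}

\begin{Lemma}\label{borel}
A subspace of a module $V$ which is stable under $\I$ and $\ell(B)$ is stable under $T_\CC$ and all the $F_i$, $i\in I$.
\end{Lemma}

\begin{proof}
Let $\mathfrak B\subseteq\End V$ be the algebra generated by the weight projections $e_\mu$ and the $F_i$. Its radical $\mathfrak r$ is the ideal generated by the $F_i$, and its characters $\chi_\mu$ are indexed by the weights of $V$. Let $\Lambda_0\subseteq P$ be the group generated by all weights that occur in vectors of the spaces $V'^B$, as $V'$ varies. Then $\Lambda_0^\perp\subseteq\I$. Let $\mathfrak A\subseteq\mathfrak B$ be generated by $\ell(B)$, $\Lambda_0^\perp$, and those $F_i$ that lie in $\I$. It suffices to prove that $\mathfrak A=\mathfrak B$.

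First, the $\chi_\mu$ are pairwise distinct on $\mathfrak A$. Suppose that $\mu\ne\mu'$ agree on $\Lambda_0^\perp$. Then $\mu-\mu'\in\Lambda_0$, so $(\mu-\mu',\nu)\neq0$ for a weight $\nu$ such that some $\xi\in V'^B$ has a nonzero component $\xi_\nu$. For $b=u_{\xi_\nu,\xi}\in B$, formula \eqref{braid} gives $\chi_\mu(\ell(b))=q^{-(\mu,\nu)}\|\xi_\nu\|^2$. This differs from $\chi_{\mu'}(\ell(b))$.

Thus $\mathfrak A+\mathfrak r=\mathfrak B$. By the Wedderburn--Malcev theorem, $g\mathfrak Ag^{-1}$ contains all $e_\mu$ for some $g\in1+\mathfrak r$. Suppose that $\mathfrak A\neq\mathfrak B$. Then $g\mathfrak Ag^{-1}$ misses some $F_ie_\mu$. Define $\delta\colon\mathfrak B\to\CC$ by $e_{\mu-\alpha_i}ye_\mu=\delta(y)F_ie_\mu$. It vanishes on $g\mathfrak Ag^{-1}$ and satisfies $\delta(yy')=\delta(y)\chi_\mu(y')+\chi_{\mu-\alpha_i}(y)\delta(y')$. Therefore
\begin{equation}\label{inner}
\delta(y)=\delta(g)\big(\chi_{\mu-\alpha_i}(y)-\chi_\mu(y)\big),\qquad y\in\mathfrak A.
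\end{equation}
This fails for $y=F_i$, so $F_i\notin\I$. For $y=\ell(b)$, by \eqref{braid}, it reads
\[
-(q_i-q_i^{-1})\,b(E_iK_{-\mu})=\delta(g)\,b(K_{\alpha_i-\mu}-K_{-\mu}),\qquad b\in B.
\]
The coideal $B$ is stable under the translation $b\mapsto b(K_{\mu-\alpha_i}\,\cdot\,)$. Hence an element of the form $y=K_i^{-1}E_i+a(K_i^{-1}-1)$ vanishes on $B$. As $\Delta(y)=y\otimes K_i^{-1}+1\otimes y$, we get $y\in\I$. Then $y^*=F_i+\bar a(K_i^{-1}-1)\in\I$, and Lemma~\ref{FK} gives $F_i\in\I$. This is a contradiction.
\end{proof}

\begin{Proposition}\label{levi}
There is $J\subseteq I$ such that $\I\subseteq\U_J$, and every nonzero $\I$-fixed vector in an irreducible module for $L_J$ has nonzero lowest coefficient.
\end{Proposition}

\begin{proof}
For each irreducible module $V(\lambda)$ of $G$, put $W_\lambda=\I v_\lambda$. Let $\xi\in V'^B$ and $x\in\I$. By \eqref{braid} and Lemma~\ref{stab}(i),
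\[
\sigma(\xi\otimes xv_\lambda)=x\,\sigma(\xi\otimes v_\lambda)\in x(v_\lambda\otimes V')\subseteq W_\lambda\otimes V'.
\]
So $W_\lambda$ is stable under $\ell(B)$. By Lemma~\ref{borel} it is stable under $T_\CC$ and the $F_i$. It follows that $\sigma$ maps $V'\otimes W_\lambda$ onto $W_\lambda\otimes V'$ for every $V'$. Hence $V'\otimes W_\lambda$ is $\I$-stable. So are $V'\otimes W_\lambda\otimes V''$ and its orthogonal complement.

This means that $\I$ vanishes on the ideal $\mathfrak a$ generated by the $u_{v,w}$ and $u_{w,v}$, for all $\lambda$, $w\in W_\lambda$ and $v\in W_\lambda^\perp$. This ideal is a coideal, and it is stable under $a\mapsto S(a)^*$. It is also stable under $S$, because the inverse of a block diagonal matrix over $\Oo/\mathfrak a$ is block diagonal. So it is a Hopf $*$-ideal.

Let $J$ be given by Lemma~\ref{subgroups}. Then $\I\subseteq\U_J$, and $W_\lambda$ is stable under $E_i$ for $i\in J$. Hence $W_\lambda$ is the whole irreducible $L_J$-module generated by $v_\lambda$.

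Now let $V$ be any irreducible module for $L_J$. Since the derived group of $G$ is simply connected, there is a character $\chi$ of $L_J$ such that the lowest weight $\lambda$ of $V\otimes\CC_\chi$ is antidominant for $G$. Then $V\otimes\CC_\chi\cong W_\lambda$. If $0\neq\xi\in V^\I$, then the line $\xi\otimes\CC_\chi$ is $\I$-stable by Lemma~\ref{stab}(i). Its orthogonal complement is $\I$-stable too, and so cannot contain the cyclic vector $v_\lambda$.
\end{proof}

\subsection{}\label{sec-local}
Fix $J$ as in Proposition~\ref{levi}. The image of $B$ in $\Oo_J$ is a coideal $*$-subalgebra whose stabilizer is $\I\cap\U_J=\I$. \emph{In this subsection and the next, we replace $G$ by $L_J$ and $B$ by this image.} By Lemma~\ref{stab}(ii) we still have $V^B=V^\I$.

Let $\Sigma$ be the set of $\lambda$ with $V(\lambda)^B\ne0$. For $\lambda\in\Sigma$, this space is spanned by a vector $\xi_\lambda$ with lowest coefficient $1$. Put $b_\lambda=u_{v_\lambda,\xi_\lambda}$. Projecting $\xi_\lambda\otimes\xi_\mu$ onto $V(\lambda+\mu)$ shows that $\Sigma$ is a monoid and that $b_\lambda b_\mu=b_{\lambda+\mu}$. Define
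\[
\Lambda=\Sigma-\Sigma,\qquad X=\{i\in J\colon(\alpha_i,\Lambda)=0\},
\]
and choose $\lambda_0\in\Sigma$ with $(\lambda_0,\alpha_i)<0$ for all $i\in J\setminus X$.

Let $\Oo^+$ be the space of functionals on $U^+T_\CC$ spanned by the maps
\[
fe^\mu\colon yt\mapsto f(y)\mu(t),\qquad y\in U^+,\ t\in T_\CC,
\]
where $\mu\in P$ and $f$ lies in the graded dual of $U^+$. It is a Hopf algebra, graded by the degree of $f$, and
\begin{equation}\label{comm}
e^\mu ae^{-\mu}=q^{(\mu,\beta)}a\qquad\text{for $a$ of degree }\beta.
\end{equation}
By the nondegeneracy of the Drinfeld pairing, $\Oo^+$ is generated by the $e^\mu$ and the elements of degrees $\alpha_i$. Restriction is a homomorphism $\res\colon\Oo_J\to\Oo^+$, and $\res(b_\lambda)=e^\lambda$.

Let $R\subseteq\Oo^+$ be the graded dual of $U^+/\sum_{k\in X}U^+E_k$, and put $A=\bigoplus_{\mu\in\Lambda}Re^\mu$. In the rest of the paper, subscripts on $\Oo^+$, $R$ and $A$ refer to the grading by level. Thus $A_0=\CC[\Lambda]$, and $R_1$ is dual to $M$ by Section~\ref{sec-M}.

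\begin{Lemma}\label{local}
{\rm(i)} $A$ is a subalgebra generated by $A_0$ and $A_1$.

{\rm(ii)} The map $\res$ is injective on $B$, and it identifies $A$ with the Ore localization of $B$ at $\{b_\lambda\colon\lambda\in\Sigma\}$.

{\rm(iii)} $\Lambda^\perp$ and $U_X$ are contained in $\I$.
\end{Lemma}

\begin{proof}
(i) The space $R$ consists of the right coinvariants for the Hopf algebra projection $\Oo^+\to\Oo_0^+$. By Radford's theorem \cite{Ra}, it is a subalgebra stable under the adjoint action of $\Oo_0^+$, and multiplication $R\otimes\Oo_0^+\to\Oo^+$ is bijective. Let $R'$ be the subalgebra generated by $R_1$. Then $R'\Oo_0^+$ is a subalgebra containing $\Oo_0^+$ and $\Oo_1^+$, hence it is all of $\Oo^+$. So $R'=R$. Now use \eqref{comm}.

(ii) Let $a\in\res(B)$ and $\mu\in\Sigma$. By \eqref{comm} there is a relation $\sum_{k=0}^n\kappa_ke^{k\mu}ae^{-k\mu}=0$ with scalars $\kappa_k$ and $\kappa_0\ne0$. Multiplying on the right by $e^{n\mu}$ gives $ae^{n\mu}\in e^\mu\res(B)$. This is the Ore condition. So the localization of $\res(B)$ is the subalgebra $\widehat B=\bigcup_{\mu\in\Sigma}\res(B)e^{-\mu}$ of $\Oo^+$.

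Say that an element of degree $\beta$ has \emph{depth} $-(\lambda_0,\beta)$. The algebra $\widehat B$ is stable under conjugation by $e^{\lambda_0}$, so it is graded by depth.

Let $\lambda\in\Sigma$. As $E_kv_\lambda=0$ for $k\in X$, every weight $\nu\neq\lambda$ of $V(\lambda)$ satisfies $-(\lambda_0,\nu-\lambda)>0$. Hence, for a nonzero weight vector $w\in V(\lambda)$, the component of greatest depth of $\res(u_{w,\xi_\lambda})$ is $\res(u_{w,v_\lambda})$. This is a nonzero element of $Re^\lambda$. The maps $w\mapsto\res(u_{w,v_\lambda})$ are injective, and their images are independent for distinct $\lambda$. It follows that $\res$ is injective on $B$, and that the component of greatest depth of any element of $\widehat B$ lies in $A$. Since $\widehat B$ is graded, $\widehat B\subseteq A$.

For the same reason $\widehat B$ contains all the $\res(u_{w,v_\lambda})$. Take $\lambda=n\lambda_0$ with $n$ large. By \eqref{pres}, these elements span $Re^\lambda$ in any given degree. Hence $\widehat B=A$.

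(iii) The inclusion $\res(B)\subseteq A$ says that the spaces $V^B$ are fixed by $\Lambda^\perp$ and killed by $E_k$, $k\in X$. Since $K_k\in\Lambda^\perp$, these elements lie in $\I$. So do their adjoints.
\end{proof}

\subsection{}
Let $\theta$ be the orthogonal involution of $P\otimes\mathbb R$ which is $-1$ on $\mathbb R\Lambda$ and $+1$ on its orthogonal complement.

\begin{Lemma}\label{gens}
Let $i\in J\setminus X$. There are unique $m\in M$ and $s_i\in\CC$ such that
\[
Y_i=F_i+mK_i^{-1}+s_i(K_i^{-1}-1)
\]
kills all the spaces $V^B$. Moreover, $m=c_i\widehat E_j$ with $c_i\neq0$ and $w_X\alpha_j=-\theta\alpha_i$. One has $\alpha_i-\theta\alpha_i\in\Lambda$, and $s_i=0$ unless $\alpha_i\in\Lambda$.
\end{Lemma}

\begin{proof}
Suppose that $m'K_i^{-1}+s'(K_i^{-1}-1)$ kills $\xi_{\lambda_0}$, where $m'\in M$. The lowest coefficient gives $s'=0$. The component of least height and \eqref{inj} then give $m'=0$. This proves uniqueness.

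For existence, consider the representation
\[
b\mapsto\begin{pmatrix}\eps(b)&b(F_i)\\0&b(K_i^{-1})\end{pmatrix}
\]
of $B$. The $b_\lambda$ act invertibly, so it extends to $A$ by Lemma~\ref{local}(ii). The diagonal entries of the extension are $\eps$ and $\chi\colon a\mapsto a(K_i^{-1})$. The remaining entry $\delta$ satisfies
\begin{equation}\label{der}
\delta(aa')=\eps(a)\delta(a')+\delta(a)\chi(a').
\end{equation}
The algebra $A_0$ is commutative, and $\chi\ne\eps$ on it because $i\notin X$. So there is $s_i\in\CC$ such that $\delta'=\delta+s_i(\chi-\eps)$ vanishes on $A_0$. The functional $\delta'$ also satisfies \eqref{der}. As $\eps$ and $\chi$ vanish in positive levels, Lemma~\ref{local}(i) shows that $\delta'$ vanishes in all levels $\geq2$. Also $\delta'(re^\mu)=\delta'(r)\chi(e^\mu)$ for $r\in R_1$. Since $R_1$ is dual to $M$, there is $m\in M$ with $\delta'(a)=-a(mK_i^{-1})$ for all $a\in A$. Then $Y_i$ vanishes on $B$, as required.

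If $m=0$, then $Y_i\in\I$, and Lemma~\ref{FK} gives $K_i\in\I$. This contradicts $(\lambda_0,\alpha_i)\ne0$. So $m\neq0$. Let $\beta$ be a weight occurring in $m$. By \eqref{der} we have $\delta'(e^\mu re^{-\mu})=q^{(\mu,\alpha_i)}\delta'(r)$ for $\mu\in\Lambda$ and $r\in R_1$. Comparing with \eqref{comm} gives
\[
(\beta-\alpha_i,\Lambda)=0.
\]
For $t\in\Lambda^\perp$, the element $\alpha_i(t)\,tY_it^{-1}$ also kills the spaces $V^B$. By uniqueness it equals $Y_i$. Hence $\beta+\alpha_i\in\Lambda$, and $s_i=0$ unless $\alpha_i\in\Lambda$. The two conditions on $\beta$ give $\beta=-\theta\alpha_i$. So $m$ is a weight vector, and it lies in a single $M_j$.

Finally, let $k\in X$. The element $E_k$ commutes with $F_i$ and kills $\xi_{\lambda_0}$. Therefore
\[
0=E_kY_i\xi_{\lambda_0}=(\ad(E_k)m)K_i^{-1}\xi_{\lambda_0}.
\]
By the first paragraph, $\ad(E_k)m=0$. Thus $m$ is a highest weight vector of $M_j$.
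\end{proof}

\begin{Lemma}\label{datum}
There is an admissible datum $\dd=(J,X,\tau,\Lambda,c,s)$ such that $V^B=V^{U(\dd)}$ for every module $V$ of $L_J$.
\end{Lemma}

\begin{proof}
The involution $\theta$ fixes $\alpha_k$ for $k\in X$, so it commutes with $w_X$. By Lemma~\ref{gens}, the isometric involution $-w_X\theta$ permutes the $\alpha_i$, $i\in J$. Call this permutation $\tau$. With $c_i$ and $s_i$ as in Lemma~\ref{gens}, we obtain a datum $\dd$. Lemmas~\ref{basic}(i) and~\ref{local}(iii) show that $U(\dd)\subseteq\I$.

Since $\I^*=\I$, the elements in Lemma~\ref{basic}(iii) belong to $\I$, and so they kill the spaces $V^B$. The uniqueness in Lemma~\ref{gens} gives $c_i'=c_i$ and $s_i'=s_i$. This is \eqref{A1}.

Let $j=\tau i\ne i$ and $(\alpha_i,\theta\alpha_i)=0$. Suppose that $i$ is adjacent to a connected component of $X$. Since $\tau$ preserves this component, $j$ is adjacent to it too. Then every simple root of the component occurs in $w_X\alpha_j$, which forces $(\alpha_i,w_X\alpha_j)<0$, a contradiction. So $\alpha_i$ and $\alpha_j$ are orthogonal to $X$ and to each other. A direct computation now gives
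\[
(q_i-q_i^{-1})[Y_i,Y_j]=c_i(K_j-K_j^{-1})K_i^{-1}-c_j(K_i-K_i^{-1})K_j^{-1}.
\]
Apply this to $\xi_{\lambda_0}$ and take the lowest coefficient. As $(\lambda_0,\alpha_i)=(\lambda_0,\alpha_j)\ne0$, we get $c_i=c_j$. This is \eqref{A2}; compare \cite[Section~5]{Ko}.

Let $\theta\alpha_i=-\alpha_i$ and $\lambda\in\Sigma$. Project $\xi_\lambda$ onto the $U_{q_i}(\mathfrak{sl}_2)$-submodule generated by $v_\lambda$. The result is nonzero and killed by $Y_i$. By Lemma~\ref{sl2}(ii), $\langle\lambda,\alpha_i^\vee\rangle$ is even. This proves \eqref{A3}.

It remains to show that $V(\lambda)^{U(\dd)}\neq0$ implies $\lambda\in\Sigma$, since this space has dimension at most $1$ and contains $V(\lambda)^B$. Let $\xi$ be a $U(\dd)$-fixed vector with lowest coefficient $1$. Then $\lambda\in\Lambda$, so there is $\mu\in\Sigma$ with $\mu+\lambda\in\Sigma$. The vector $\xi_\mu\otimes\xi$ is fixed by $U(\dd)$. By Lemma~\ref{basic}(ii), its projection onto $V(\mu+\lambda)$ is $\xi_{\mu+\lambda}$. Hence $b_\mu u_{v_\lambda,\xi}=b_{\mu+\lambda}$. Applying the map $\Pi$ of Lemma~\ref{stab} gives $b_\mu u_{v_\lambda,p\xi}=b_{\mu+\lambda}\ne0$. So $p\xi\ne0$ and $\lambda\in\Sigma$.
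\end{proof}

\subsection{}\label{demo}
We return to the original group $G$ and prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
If $\dd$ is admissible, then $B(\dd)$ is a coideal $*$-subalgebra by Lemmas~\ref{basic} and~\ref{stab}(iii). Conversely, let $B$ be a coideal $*$-subalgebra. Proposition~\ref{levi} and Lemma~\ref{datum} give an admissible datum $\dd$ with $V^\I=V^{U(\dd)}$ for all modules of $L_J$, and hence for all modules of $G$. By Lemma~\ref{stab}(ii), $B=B(\dd)$.

Suppose that $B(\dd)=B(\dd')$ for admissible data $\dd$, $\dd'$, and assume that there is $j\in J\setminus J'$. Let $\omega_j\in P$ be a fundamental weight. Let $\eta$ be the tensor product of the lowest weight vector of $V(-\omega_j)$ and the highest weight vector of its dual. It spans a trivial module for $L_{J'}$, so it is fixed by $U(\dd')$. But $F_j\eta\ne0$, so $\eta$ is not killed by the generator $F_j$ or $Y_j$ of $U(\dd)$. This contradiction and symmetry show that $J=J'$.

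Every module for $L_J$ is a summand of a module for $G$. So $U(\dd)$ and $U(\dd')$ have the same fixed vectors in all modules for $L_J$. By Proposition~\ref{CH}, $\Lambda$ and $\Lambda'$ have the same antidominant elements for $L_J$.

Let $2\rho_J$ and $2\rho_X$ be the sums of the positive roots for $J$ and $X$. The group $\Lambda$ is orthogonal to $X$ and contains $\lambda_0=\theta(2\rho_J)-2\rho_J=4\rho_X-4\rho_J$. This weight pairs negatively with every $\alpha_i$, $i\in J\setminus X$. So $\Lambda$ is generated by its antidominant elements, and $\Lambda=\Lambda'$.

Now $X=\{i\in J\colon(\alpha_i,\Lambda)=0\}$, and $(\alpha_i-\theta\alpha_i)/2$ is the projection of $\alpha_i$ onto $\mathbb R\Lambda$. Hence $X=X'$ and $\tau=\tau'$. Finally, $Y_i-Y_i'$ kills the fixed vector of the $L_J$-module $V(\lambda_0)$. The first paragraph of the proof of Lemma~\ref{gens} gives $s_i=s_i'$ and $c_i=c_i'$.
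\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We spell out a special case of the duality in \cite{DY}. Let $(N,F)$ be a point of $\M$. Since $\M$ is indecomposable, $F$ is faithful and every object is a summand of some $N\otimes V$. Identify $F(N\otimes V)$ with $V$. Then $F$ identifies $\Hom(N,N\otimes V)$ with a subspace $Z(V)\subseteq V$.

These subspaces are functorial in $V$, and $Z(V)\otimes Z(V')\subseteq Z(V\otimes V')$. Let $r\in V\otimes\overline V$ be the invariant vector that defines the duality. If $\xi\in Z(V)$, then $(\xi^*\otimes\id)r\in Z(\overline V)$, and the coefficients of this vector span the same space as the $u_{v,\xi}^*$. So the $u_{v,\xi}$ with $\xi\in Z(V)$ span a coideal $*$-subalgebra.

By Theorem~\ref{main}, $Z(V)=V^{U(\dd)}$ for a unique admissible datum $\dd$. By Frobenius reciprocity, $F$ maps $\Hom(N\otimes V,N\otimes V')$ onto $\Hom_{U(\dd)}(V,V')$. Hence $F$ lifts to an equivalence $\M\to\M(\dd)$ which respects the points. Equivalent triples $(\M,N,F)$ give the same subspaces $Z(V)$, so $\dd$ is unique.
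\end{proof}

\begin{proof}[Proof of Corollary~\ref{idem}]
An idempotent state $\varphi$ acts on each module as an idempotent contraction, hence as an orthogonal projection. Since $\varphi$ is Hermitian, this gives $\varphi\circ S=\varphi$. So $\varphi$ is invariant under $S^2$, and it commutes with $K_{2\rho}$, where $2\rho$ is the sum of the positive roots.

The map $(\id\otimes\varphi)\Delta$ is unital, completely positive and idempotent, and it preserves the faithful Haar state. Its image in $\Oo$ is therefore a coideal $*$-subalgebra $B(\dd)$, and $V^{B(\dd)}=\varphi V$. These spaces are stable under the imaginary powers of $K_{2\rho}$, which lie in $T$. By Theorem~\ref{main}, these elements fix $\dd$. For $i\in J\setminus X$ we would have $(2\rho,\alpha_i-\theta\alpha_i)>0$, which is incompatible with \eqref{conj}. So $X=J$.

Then $U(\dd)$ is a Hopf $*$-subalgebra, and it defines a closed quantum subgroup. The Haar state of this subgroup is the orthogonal projection onto $V^{U(\dd)}$, which is $\varphi$.
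\end{proof}

\begin{Example}\label{ex}
Let $G=SU(2)$, with simple root $\alpha$. The data with $X=J$ give the quotients by the closed subgroups of $T$, and the algebra $\CC$. For $J=I$ and $X=\varnothing$, the group $\Lambda$ is $\ZZ\alpha$ or $2\ZZ\alpha$. In the first case $s$ is a real parameter up to conjugacy, and we obtain the nonstandard Podle\'s spheres. In the second case $s=0$, and we obtain the quantum real projective plane. This is the list of \cite{To2} for $q>0$.

Now let $G=SU(3)$, with fundamental weights $\omega_1,\omega_2$ and root lattice $Q$. Up to conjugation by $T$ and the symmetry of the Dynkin diagram, the admissible data are the following.
\begin{itemize}
\item $J=\varnothing$, with any $\Lambda\subseteq P$. These give the quotients by the closed subgroups of $T$.
\item $J=X=\{1\}$, with $\Lambda\subseteq\ZZ\omega_2$. These give the quantum sphere $S^5_q$, the quantum lens spaces, and the standard quantum projective plane.
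\item $J=\{1\}$ and $X=\varnothing$, with $2\alpha_1\in\Lambda\subseteq\ZZ\alpha_1+\ZZ\omega_2$ and $c_1=q^{-2}$. Here $s_1$ is any real number if $\alpha_1\in\Lambda$, and $s_1=0$ otherwise.
\item $J=I$, $X=\varnothing$ and $\tau=\id$, with $c_1=c_2=q^{-2}$, $s=0$, and $\Lambda=2P$ or $2Q$. These give Noumi's quantization of $SU(3)/SO(3)$ \cite{No} and its quotient by the center.
\item $J=I$, $X=\varnothing$ and $\tau\ne\id$, with $\Lambda=\ZZ(\alpha_1+\alpha_2)$, $s=0$, $c_1>0$ and $c_1c_2=q^{-1}$. This is a one-parameter family of quantum projective planes, as in \cite{DN}.
\item $J=X=I$, which gives $B=\CC$.
\end{itemize}
The case $J=I$, $X=\{1\}$ is excluded by \eqref{A1}, because $l_2=1$. By Theorem~\ref{main}, $\Oo(SU_q(3))$ has no other coideal $*$-subalgebras.
\end{Example}

\end{document}
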